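# White noise solutions of the inviscid SQG equations: existence at the endpoint and non-uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct stationary solutions of the inviscid surface quasi-geostrophic (SQG) equation whose law at every time is white noise, although the nonlinearity has infinite variance. We also prove that white noise solutions are not unique, both for SQG and for all modified SQG equations with sufficiently small smoothing parameter. Non-uniqueness occurs instantaneously and from almost every initial datum. For these modified equations the Liouville operator is not essentially skew-adjoint, and the continuity equation has distinct bounded solutions with the same initial density.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with normalized Lebesgue measure, consider
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=u(\theta)=\nabla^\perp\Lambda^{-1-\delta}\theta,\qquad \Lambda=(-\Delta)^{1/2}.$$
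This is SQG for $\delta=0$, modified SQG for $0<\delta<1$, and the Euler equation for $\delta=1$. Write $\theta=\sum_{k\ne0}\theta_ke_k$, where $e_k=e^{ik\cdot x}$ and $\theta_{-k}=\bar\theta_k$. The equation becomes
$$\dot\theta_k=B_k(\theta):=\sum_{p+q=k}c(p,q)\theta_p\theta_q,\qquad c(p,q)=\tfrac12(p^\perp\!\cdot q)\big(|p|^{-1-\delta}-|q|^{-1-\delta}\big).\tag{1}$$
Let $\mu$ be white noise, also called the enstrophy measure: the $\theta_k$ are standard complex Gaussians, independent up to the reality condition. It lives on $H^{-1-}=\bigcap_{s<-1}H^s$. Up to normalization, it is the measure of [NPST] written in the variable $\theta$.

**Definition.** A *white noise solution* on a time interval is a process with continuous paths in $H^{-1-}$ such that $\theta(t)$ has law $\mu$ for each $t$, and
$$\langle\theta(t)-\theta(s),\varphi\rangle=\lim_{N\to\infty}\int_s^t\langle\theta^N,u(\theta^N)\cdot\nabla\varphi\rangle\,dt'\quad\text{in }L^4,\qquad\theta^N=\zeta(D/N)\theta .\tag{2}$$
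This is required for all $s,t$, all $\varphi\in C^\infty$, and every real, even, bounded, rapidly decreasing $\zeta$ that is continuous at $0$ with $\zeta(0)=1$.

A white noise solution is *branching* if, for $\mu$-a.e. $x$ and every $T>0$, the conditional law of $\theta|_{[0,T]}$ given $\theta(0)=x$ is not a Dirac mass.

For $\delta>0$ the series $B_k$ converges in every $L^r(\mu)$, $r<\infty$. Then (2) says exactly that $\theta_k(t)-\theta_k(s)=\int_s^tB_k(\theta)\,dt'$, which is the notion of solution in [AC, NPST, F, FS]. For $\delta=0$ the variance of $B_k$ diverges logarithmically.

### Previous results

Stationary white noise solutions were constructed by Albeverio and Cruzeiro [AC] for $\delta=1$, and by Nahmod, Pavlović, Staffilani and Totz [NPST] for $0<\delta\le1$. Flandoli [F] and Flandoli and Saal [FS] obtained them as limits of point vortices. Two questions were left open.

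*Existence for SQG.* The divergence at $\delta=0$ stops the constructions of [NPST, FS, LZ]. Totz [T] treats an equation with added dissipation and noise. The invariant measure of Földes and Sy [FöS] lives on much more regular functions. The stationary solutions of [HLZZ] are forced and non-Gaussian.

*Uniqueness.* This question is raised in [NPST, F], and [FS] call it a major open problem. To my knowledge it has not been decided for any $\delta\in(0,1]$. For the associated continuity equation, existence is known in the Euler case [DFR] and uniqueness is left open [F, FL]. See [AF] for the uniqueness problem for the generator. Convex integration gives non-unique weak solutions of SQG [BSV, BJN], but these are not distributed as white noise.

### New results

**Theorem A.** *Let $\delta=0$. There are infinitely many laws of stationary white noise solutions of SQG on $\mathbb R$. At least one of them is branching.*

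For $\delta>0$ let $L=\sum_kB_k\,\partial/\partial\theta_k$ be the Liouville operator. A *test function* is a $C^1$ function of finitely many modes which, together with its gradient, grows at most polynomially. A family of densities $\rho_t$ solves the *continuity equation* if $\frac d{dt}\int\rho_t\psi\,d\mu=\int\rho_tL\psi\,d\mu$, in integrated form, for all test functions $\psi$.

**Theorem B.** *There is an absolute constant $\delta_0>0$ such that the following hold for every $\delta\in(0,\delta_0]$.*

1. *There is a branching stationary white noise solution.*
2. *There are infinitely many laws of stationary white noise solutions.*
3. *On every interval $[0,T]$ the continuity equation has a solution with $\rho_0=1$ and $\frac12\le\rho_t\le\frac32$ that differs from the constant solution $1$.*
4. *$L$, defined on test functions, is not essentially skew-adjoint in $L^2(\mu)$.*

The constant $\delta_0$ is small, and the Euler case is not decided here. The solutions in Theorem A are limits of Galerkin systems with viscosity and noise acting only on frequencies that tend to infinity, or mixtures of such limits. No claim is made about the inviscid Galerkin approximations.

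### Method

Both proofs exploit the logarithmic divergence. Pairs of frequencies in a range of logarithmic width $\ell\lesssim1/\delta$ force a lower mode with variance $\ell$ times that of its local interactions.

For small $\delta>0$, this lets us cancel an error in the Liouville equation by a higher-frequency corrector, gaining a factor $\ell^{-1/2}$ at each step (§3). The resulting eigenfunction of $L^*$ is so nearly bounded that it can be converted into trajectories (§4). For $\delta=0$, $\ell$ is unlimited. A viscosity and noise acting in one direction can then be reproduced by the nonlinearity from arbitrarily high frequencies (§5).

Cancelling errors by high-high interactions is familiar from convex integration and from [C]. We also use Fock space calculus as in [GP], contraction estimates as in [NO], the passage from densities to trajectories as in [BCD], the Itô trick [GJ], and perturbed test functions [PSV].

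## 2. Preliminaries

The coefficient $c$ is real, symmetric and even, and $c(p,q)+c(q,s)+c(s,p)=0$ when $p+q+s=0$. Let $k=p+q$ and $0\le\delta\le1$. From $|p^\perp\cdot q|\le|p||k|$ and $1-x^{1+\delta}\le2(1-x)$ on $[0,1]$, we get
$$|c(p,q)|\le|k|^2|p|^{-\delta}|q|^{-1}\qquad(|p|\le|q|).\tag{3}$$
Taylor expansion gives
$$c(p,k-p)=-\tfrac{1+\delta}2(p^\perp\!\cdot k)(p\cdot k)|p|^{-3-\delta}+O(|k|^3|p|^{-2-\delta})\qquad(|p|\ge2|k|).\tag{4}$$
By (3), $\|B_k\|_2\le C_\delta|k|^{2-\delta}$ for $0<\delta\le\frac12$.

A *polynomial* always depends on finitely many modes. We use standard Gaussian analysis [J], in particular hypercontractivity:
$$\|F\|_r\le r^{d/2}\|F\|_2\qquad(r\ge2)\tag{5}$$
for Hilbert-space-valued polynomials $F$ of degree at most $d$.

Put $\partial_k=\partial/\partial\theta_k$, treating $\theta_k$ and $\theta_{-k}$ as independent variables. Its adjoint in $L^2(\mu)$ is $\partial_k^*=\theta_k-\partial_{-k}$. The Wick monomials $\partial^*_{k_1}\cdots\partial^*_{k_d}1$ form an orthogonal basis. We call $k_1,\dots,k_d$ the *particles* of the monomial.

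Substituting $\theta_p=\partial_p^*+\partial_{-p}$ and using the cyclic identity for $c$ gives
$$L=A_c-A_c^*,\qquad A_\kappa:=\sum_{p,q}\kappa(p,q)\,\partial_p^*\partial_q^*\partial_{p+q}.\tag{6}$$
Thus $L$ either splits one particle or merges two.

Let $B_k^N$ be the sum (1) restricted to $|p|,|q|\le N$. The Galerkin field $(B_k^N)_{|k|\le N}$ is divergence free and preserves $\sum|\theta_k|^2$, so it preserves the Gaussian measure. Hence $L$ is skew-symmetric on test functions. When $\delta=0$, this statement and (6) hold for each Galerkin truncation.

**Lemma 1.** *Suppose that $\theta(t)$ has law $\mu$ for all $t$, that each $\theta_k$ is continuous, and that $\|\theta_k(t)-\theta_k(s)\|_4\le C|k|^6|t-s|^{1/2}$ for $|t-s|\le1$. Then $\theta$ is almost surely continuous in $H^{-1-}$.*

*Proof.* Cut a unit interval into $J=|k|^{24}$ equal pieces. By Kolmogorov's criterion, the oscillation of $\theta_k$ on each piece has fourth moment $O(|k|^{24}J^{-2})$. The largest oscillation is therefore $O(1)$ in $L^4$. The values at the endpoints are Gaussian, so $\mathbb E\sup|\theta_k|^2\lesssim\log(2+|k|)$. Thus $\sum_k|k|^{2s}\sup|\theta_k|^2<\infty$ almost surely for every $s<-1$. ∎

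## 3. Nearly bounded eigenfunctions

Let $\lambda$ be a large absolute constant, and set
$$\ell=\log\lambda,\qquad 0<\delta\le\delta_0:=1/\ell,\qquad z=2-\delta,\qquad r=\ell^2,\qquad N_n=\lambda^{3n}.$$
In this section the constants in $\lesssim$ do not depend on $\lambda$ or $\delta$. Define the *shells* $\Sigma_0=\{|k|=1\}$ and $\Sigma_n$, and their *cores* $\mathcal C_n$, by
$$\Sigma_n=\{N_{n-1}<|k|\le N_n\},\qquad\mathcal C_n=\{\lambda N_{n-1}\le|k|\le\lambda^2N_{n-1}\}\qquad(n\ge1).$$
On two adjacent shells, $|k|^\delta$ varies by at most an absolute factor. Let $\Pi_n$ be conditional expectation given the modes $|k|\le N_n$. Let $E_n$ and $E_{\ge i}$ denote integration over the modes of $\Sigma_n$ and of $\bigcup_{j\ge i}\Sigma_j$.

For $m\ge1$ choose $k_m\in\mathcal C_m$, and put $\xi_m=\sqrt2\operatorname{Re}\theta_{k_m}$ and $\sigma_m=N_m^z$.

**Proposition 2.** *If $\lambda$ is large enough, the following hold.*

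(a) *For every $m$ there is a real $f\in L^2(\mu)$ with $\Pi_mf=\xi_m$ and $\mathbb E[fL\psi]=\sigma_m\mathbb E[f\psi]$ for all test functions $\psi$.*

(b) *For every $\varepsilon>0$ there is $G<\infty$ with the following property. For every $m$ there are real functions $g,h$ such that, for all test functions $\psi$,*
$$|g|\le G,\qquad\|\Pi_mg-\xi_m\|_1\le\varepsilon,\qquad\|h\|_1\le\varepsilon,\qquad\mathbb E[gL\psi]=\sigma_m\mathbb E[(g+h)\psi].$$

### 3.1. Two kernel bounds

For a symmetric kernel put $[\kappa]^2=\sup_k\sum_{p+q=k}|\kappa(p,q)|^2$. In terms of symmetric tensors, $A_\kappa$ applies a map of norm $[\kappa]$ to one of $d$ slots and then symmetrizes. Hence
$$\|A_\kappa F\|_2+\|A_\kappa^*F\|_2\lesssim(d+1)^{3/2}[\kappa]\,\|F\|_2\qquad(\deg F\le d).\tag{7}$$
If $\kappa\ge0$, the matrix of $A_\kappa$ in the Wick basis is nonnegative. So (7) also bounds any operator whose matrix is dominated entrywise by that of $A_\kappa+A_\kappa^*$.

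For $1\le a\le b$ define
$$\kappa_{a,b}(p,q)=\frac{|c(p,q)|}{(b+\max(|p|,|q|))^z}\,\mathbf 1_{\{\min(|p|,|q|,|p+q|)\le a\}}.$$
Then
$$[\kappa_{a,b}]\lesssim(a/b)^{1-\delta}\le(a/b)^{1/2}.\tag{8}$$
To see this, let $|p|\le|q|$. If $|p|\le2a$, then (3) gives $\kappa_{a,b}\le4|p|^{-\delta}b^{\delta-1}$. If $|p|>2a$, only $|p+q|\le a$ contributes, and $\kappa_{a,b}\le a^2|p|^{-2-\delta}b^{\delta-1}$. Summing the squares over $p$ gives (8).

### 3.2. The correctors

For $k\in\Sigma_n$ let
$$Q_k=\sum_{p+q=k,\ p,q\in\mathcal C_{n+1}}c(p,q)\theta_p\theta_q,\qquad V_k=\mathbb E|Q_k|^2 .$$
By (4), each dyadic annulus well inside $\mathcal C_{n+1}$ contributes $\gtrsim|k|^{2z}$ to $V_k$. Therefore
$$V_k\gtrsim\ell\,|k|^{2z}.\tag{9}$$

On polynomials in the modes $|k|\le N_n$, define
$$D_n=\sum_{k\in\Sigma_n}Q_k\partial_k,\qquad\mathcal S_n=\sum_{k\in\Sigma_n}V_k\partial_k^*\partial_k .$$
The operator $\mathcal S_n$ multiplies a Wick monomial by the sum of $V_k$ over its particles in $\Sigma_n$. In particular it is invertible on the kernel of $E_n$.

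For $k\in\Sigma_n$ we have $\Pi_nQ_k=0$ and $\Pi_n(Q_k\bar B_{k'})=V_k\mathbf 1_{k=k'}$. So for two such polynomials $v,v'$,
$$\langle LD_nv,v'\rangle=-\langle D_nv,Lv'\rangle=-\langle\mathcal S_nv,v'\rangle .$$
That is,
$$\Pi_nD_n=0,\qquad\Pi_nLD_n=-\mathcal S_n.\tag{10}$$

Fix $m$ and write $\sigma=\sigma_m$. Starting from $w_m=\xi_m$, define real polynomials by
$$f_n=w_m+\dots+w_n,\qquad R_n=\Pi_n(\sigma+L)f_n,\qquad w_{n+1}=D_n\mathcal S_n^{-1}R_n .$$
This recursion makes sense because
$$E_nR_n=\Pi_{n-1}(\sigma+L)f_n=0.\tag{11}$$
For $n=m$, (11) holds because $|k_m|>2N_{m-1}$. The induction step is (10).

The operator $L$ raises the total degree by at most one, and the degree in any given set of modes by at most two. The operator $D_n$ replaces one particle in $\Sigma_n$ by two in $\mathcal C_{n+1}$. Induction gives the following facts.

- For $n>m$, each monomial of $w_n$ has exactly two particles in $\Sigma_n$. Both lie in $\mathcal C_n$, and their sum lies in $\Sigma_{n-1}$.
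- For $i\le n$, the degree in the shells of index $\ge i$ is at most $3(n-i)+2$ for $w_n$, and at most $3(n-i)+4$ for each $\Pi_nLw_j$ with $j\le n$.
- The total degree of $w_n$ is at most $2(n-m)+1$.

### 3.3. The main estimate

**Lemma 3.** *If $\lambda$ is large enough, then $\|w_n\|_r\le C_{\lambda,\delta}\,4^{-(n-m)}$ for all $n\ge m\ge1$.*

*Proof.* Put $x_n=\|(E_nw_n^2)^{1/2}\|_r$. Applying (5) in the modes of $\Sigma_n$ gives $\|w_n\|_r\le rx_n$, so it suffices to bound $x_n$.

For $F$ with $E_nF=0$, define the sublinear expression
$$\mathcal G F=\Big(\sum_{k\in\Sigma_n}V_k|\partial_k\mathcal S_n^{-1}F|^2\Big)^{1/2}.$$
Then $x_{n+1}=\|\mathcal GR_n\|_r$ and $E_n(\mathcal GF)^2=E_n|\mathcal S_n^{-1/2}F|^2$. If $F$ has degree at most $d$ in the shells of index $\ge i$, where $i\le n$, then (5) in those shells gives
$$\|\mathcal GF\|_r\le r^{d/2}\big\|(E_{\ge i}|\mathcal S_n^{-1/2}F|^2)^{1/2}\big\|_r.\tag{12}$$
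We have $x_m=1$. Since $R_m$ has degree two and $\|R_m\|_2\le C_\delta N_m^z$, (9) and (12) give $x_{m+1}\le C_{\lambda,\delta}$.

Now let $n>m$. Let $L^{(i)}$ be the part of (6) made of the triads $(p,q,p+q)$ that lie in shells of index $\le n$ and whose lowest shell is $\Sigma_i$. It acts only on the shells of index $\ge i$. By (11),
$$R_n=\sigma w_n+\sum_{j=m}^n\sum_{i\le j}(1-E_n)L^{(i)}w_j.$$
By (9) and (12), $\|\mathcal G(\sigma w_n)\|_r\lesssim r\lambda^{-z}x_n$.

*Terms with $i<n$.* Put $t=n-i$. Consider a triad of $L^{(i)}$ that acts on a monomial of $w_j$ and produces a monomial with at least one particle in $\Sigma_n$. We claim that there are $a,b$, depending only on $i,j,n$, with $a/b\le\lambda^{-t}$, such that:

- the smallest member of the triad has modulus at most $a$;
- the output has a particle in $\Sigma_n$ of modulus $\gtrsim b+\max(|p|,|q|)$.

Suppose first that $j<n$. All input particles have modulus at most $N_{n-1}/\lambda$. The operation must therefore be a splitting whose larger product lies in $\Sigma_n$. Take $a=\min(N_i,N_{n-1}/\lambda)$ and $b=N_{n-1}$.

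Suppose next that $j=n$, and take $a=N_i$ and $b=\lambda N_{n-1}$. Merging the two core particles would leave no particle in $\Sigma_n$. So one of them survives, and it has modulus at least $b$. If $\max(|p|,|q|)>4b$, then two members of the triad lie in $\Sigma_n$ and have modulus comparable to this maximum. They are not both annihilated, so one of them is created. This proves the claim.

By the claim and (9), on the monomials of $w_j$ the matrix of $\mathcal S_n^{-1/2}(1-E_n)L^{(i)}$ is dominated by a constant times that of $A_{\kappa_{a,b}}+A^*_{\kappa_{a,b}}$. Freeze the shells below $\Sigma_i$ and apply (7) and (8). Then (12) and Jensen's inequality give
$$\|\mathcal G(1-E_n)L^{(i)}w_j\|_r\lesssim r^{(3t+4)/2}\,t^{3/2}\lambda^{-t/2}x_j\lesssim\eta^tx_j,\qquad\eta:=r^4\lambda^{-1/2}.\tag{13}$$

*The term $i=j=n$.* Here (12) would lose too much, so we use concentration. Freeze the lower shells. Then $w_n$ becomes $w=\sum_{k\in\Sigma_{n-1}}v_kQ_k$. Put $\alpha_k=|v_k|V_k^{1/2}$, and normalize so that $E_n|w|^2=\sum\alpha_k^2=1$.

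The kernel of $w$ is $\omega(h,s)=v_{h+s}c(h,s)$ for $h,s\in\mathcal C_n$. By (3) and (9),
$$\|\omega\|_{\ell^2}\le1,\qquad|\omega(h,s)|\lesssim\alpha_{h+s}/|h|.$$
The merging part of $L^{(n)}$ kills $w$, so $L^{(n)}w$ lies in the third chaos. Thus $\mathcal GL^{(n)}w=|X|$ for a vector
$$X_h=\sum_{p,q}\mathcal T(h,p,q):\!\theta_p\theta_q\!:\,,\qquad h\in\Sigma_n,$$
with $\mathcal T$ symmetric in $p,q$. By (3) and (9), $|\mathcal T|$ is bounded by a constant times the symmetrization of
$$\mathcal T_0(p,q,s)=\ell^{-1/2}\kappa(p,q)\,|\omega(p+q,s)|,\qquad\kappa(p,q)=\frac{|p+q|^2}{\max(|p|,|q|)^3}.$$
Since $[\kappa]\lesssim1$, we obtain $E_n|X|^2=2\|\mathcal T\|_{\ell^2}^2\lesssim\ell^{-1}$.

Put $b=\lambda N_{n-1}$. Using also $\kappa(p,q)\lesssim|p+q|^{-1}$, we find
$$\sum_{p,q}\mathcal T_0(p,q,s)^2\lesssim\sum_h|\omega(h,s)|^2\lesssim b^{-2},\qquad\sum_{q,s}\mathcal T_0(p,q,s)^2\lesssim\sum_{|h|\ge b}|h|^{-4}\lesssim b^{-2}.$$
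So every slice of $\mathcal T$ with one index fixed has $\ell^2$ norm $\lesssim b^{-1}$.

Moreover, $\mathcal T(h,p,q)=0$ unless $|h+p+q|\le N_{n-1}$. Fixing two indices therefore leaves $O(N_{n-1}^2)$ choices for the third. View $\mathcal T$ as a matrix $\mathcal M$, with any one index against the other two. Cauchy–Schwarz gives
$$\|\mathcal M\|_{\rm op}\lesssim N_{n-1}/b=\lambda^{-1}.$$

By Wick's product formula, the kernels of $|X|^2-E_n|X|^2$ are constant multiples of the contractions of $\mathcal T$ with $\bar{\mathcal T}$ over one index and over two indices. Each has norm
$$\|\mathcal M\mathcal M^*\|_{\rm HS}\le\|\mathcal M\|_{\rm op}\|\mathcal T\|_{\ell^2}\lesssim\lambda^{-1}$$
for one of these matrices $\mathcal M$. Applying (5) to this quartic polynomial gives $(E_n|X|^r)^{1/r}\lesssim\ell^{-1/2}+r\lambda^{-1/2}$. Undoing the normalization and integrating over the lower shells, we obtain
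$$\|\mathcal GL^{(n)}w_n\|_r\lesssim(\ell^{-1/2}+\eta)x_n.\tag{14}$$

*Conclusion.* Summing these bounds gives, with an absolute constant $C$,
$$x_{n+1}\le C(\ell^{-1/2}+\eta)x_n+C\sum_{m\le j<n}\eta^{n-j}x_j\qquad(n>m).$$
Both $\ell^{-1/2}$ and $\eta=\ell^8\lambda^{-1/2}$ tend to zero as $\lambda\to\infty$. For large $\lambda$, induction gives $x_n\le C_{\lambda,\delta}4^{-(n-m)}$. ∎

### 3.4. Proof of Proposition 2

By Lemma 3, $f=\sum_{n\ge m}w_n$ converges in $L^r$. By (10), $\Pi_mf=\xi_m$. For a test function $\psi$ and large $n$, (11) and skew-symmetry give $\mathbb E[f_n(\sigma-L)\psi]=0$. Letting $n\to\infty$ proves (a).

In the proof of (b), constants may depend on $\lambda$ and $\delta$ but not on $m$. Only triads with $|p+q|\le2N_n$ act on $w_n$. By (7) and Lemma 3,
$$\|Lw_n\|_2\le C(n-m+1)^{3/2}N_n^z\|w_n\|_2\le C\sigma\lambda^{6(n-m)}.$$

Choose a smooth $\chi$ with $\chi(s)=s$ on $[-1,1]$, $|\chi|\le2$ and $0\le\chi'\le1$. For $K\ge1$ put
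$$K_n=2^{-(n-m)}K,\qquad g=\sum_{n\ge m}K_n\chi(w_n/K_n),\qquad d_n=w_n-K_n\chi(w_n/K_n).$$
Then $|g|\le4K$. By the chain rule, $|d_n|\le|w_n|$ and $|Ld_n|\le|Lw_n|$. Both $d_n$ and $Ld_n$ vanish outside $\{|w_n|>K_n\}$. By Lemma 3, this set has measure at most $CK^{-r}2^{-r(n-m)}$. Hence
$$\sum_n\big(\|d_n\|_1+\sigma^{-1}\|Ld_n\|_1\big)\le CK^{-r/2}\sum_{t\ge0}(\lambda^62^{-r/2})^t.$$
Since $r=(\log\lambda)^2$, the series converges for large $\lambda$. Choose $K$ so that the right side is at most $\varepsilon$.

Now $g=f-\sum d_n$. Part (a) and skew-symmetry give (b), with $h=\sum(d_n+\sigma^{-1}Ld_n)$. ∎

## 4. Proof of Theorem B

Part 4 follows from Proposition 2(a), since the range of $\sigma_m-L$ is not dense. For the other parts we use the following result.

**Superposition principle** [AT, Theorem 7.1]. *Let $b:\mathbb R^{\mathbb N}\to\mathbb R^{\mathbb N}$ be Borel. Let $(\nu_t)_{t\in[0,T]}$ be a weakly continuous curve of probability measures with $\int_0^T\!\int|b^i|\,d\nu_t\,dt<\infty$ for every $i$. Suppose that $\frac d{dt}\int\psi\,d\nu_t=\int b\cdot\nabla\psi\,d\nu_t$ in distributions, for all $C^1_b$ cylinder functions $\psi$. Then the $\nu_t$ are the marginals of a probability measure on integral curves of $b$.*

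By normalization, the same holds for finite positive measures. We fix Borel versions of the $B_k$.

### 4.1. From eigenfunctions to trajectories

**Lemma 4.** *Take $\varepsilon,G,m,g,h$ as in Proposition 2(b), and put $\sigma=\sigma_m$ and $\tau=1/\sigma$. There are a white noise solution $\mathbf P$ on $[0,2\tau]$ and a random variable $Y$ with $|Y|\le e^2G$ such that*
$$\big\|\mathbf E[Y\mid\theta(t)=\cdot\,]-e^{\sigma t}g\big\|_{L^1(\mu)}\le e^2\varepsilon\qquad(0\le t\le2\tau).$$

*Proof.* Put $\beta=(2e^2G)^{-1}$, and define
$$\rho_t=\tfrac12+\beta e^{\sigma t}g,\qquad s_t=-\beta\sigma e^{\sigma t}h\,\mathbf 1_{[0,2\tau]}(t).$$
On $[0,2\tau]$ we have $0\le\rho_t\le1$ and
$$\tfrac d{dt}\mathbb E[\rho_t\psi]=\mathbb E[\rho_tL\psi]+\mathbb E[s_t\psi],\qquad\int\|s_t\|_1\,dt\le\beta e^2\varepsilon.$$

To remove the source, add a real coordinate $y$ and set
$$\nu_t=\delta_{y=0}\otimes\rho_t\mu+\big(\mathbf 1_{y<0}\,s^+_{t-y}+\mathbf 1_{y>0}\,s^-_{t-y}\big)\,dy\otimes\mu .$$
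Let $b=(0,B)$ on $\{y=0\}$ and $b=(1,0)$ elsewhere. The boundary terms at $y=0$ cancel $s_t=s_t^+-s_t^-$. So $\nu_t$ solves the continuity equation for $b$ without a source, and the superposition principle applies.

Along every integral curve, $y$ is nondecreasing. The curves with $y(0)<0$ or $y(2\tau)>0$ have total mass at most $\beta e^2\varepsilon$. All other curves have $y\equiv0$ and solve (1). They form a measure $\mathbf Q$ whose marginals $q_t\mu$ satisfy
$$0\le q_t\le\rho_t\le1,\qquad\|\rho_t-q_t\|_1\le\beta e^2\varepsilon .$$

Both $q_t$ and $1$ solve the continuity equation. So $(1-q_t)\mu$ are the marginals of a second measure $\mathbf Q'$ on solutions of (1). The law $\mathbf P=\mathbf Q+\mathbf Q'$ has marginal $\mu$ at every time, and by Lemma 1 it is a white noise solution.

Take $Y=\beta^{-1}(d\mathbf Q/d\mathbf P-\frac12)$. Its conditional expectation given $\theta(t)$ is $\beta^{-1}(q_t-\frac12)$, which proves the lemma. ∎

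Any white noise solution on $[0,T]$ extends to one on $\mathbb R$ whose law is $T$-periodic. To construct it, concatenate copies that are conditionally independent given their common endpoints. Averaging over shifts in $[0,T]$ then gives a stationary solution.

Apply this to the solutions of Lemma 4, for all $m$ and all $\varepsilon\in\{1,\frac12,\frac13,\dots\}$. Let $\mathbf P^*$ be a mixture, with positive weights, of these countably many stationary solutions.

### 4.2. Part 1: $\mathbf P^*$ is branching

Fix $T>0$. Let $U$ be the Borel set of initial data for which the conditional law under $\mathbf P^*$ on $[0,T]$ is a Dirac mass. It suffices to show $\mu(U)=0$.

Fix $\varepsilon$ and let $m\to\infty$, so that $\tau\to0$. Take $\mathbf P$ and $Y$ from Lemma 4. The stationary version of $\mathbf P$ is absolutely continuous with respect to $\mathbf P^*$. So, once $\tau\le T$, there is $s\in[0,\tau]$ such that, under $\mathbf P$, $\theta(s+\tau)$ is a function of $\theta(s)$ on the event $\{\theta(s)\in U\}$.

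Put $\gamma=\|g\mathbf 1_U\|_1$ and $W=\operatorname{sgn}g(\theta(s+\tau))$. Conditioning on $\theta(s)$ and on $\theta(s+\tau)$ respectively gives
$$\mathbf E[YW\mathbf 1_U(\theta(s))]\le e^{\sigma s}\gamma+e^2\varepsilon,\qquad\mathbf E[YW\mathbf 1_U(\theta(s+\tau))]\ge e^{\sigma s+1}\gamma-e^2\varepsilon.$$
For every test function $\psi$,
$$\mathbf E|\mathbf 1_U(\theta(s+\tau))-\mathbf 1_U(\theta(s))|\le2\|\mathbf 1_U-\psi\|_1+\tau\|L\psi\|_1 .$$
The left side therefore tends to zero as $m\to\infty$. Since $G$ does not depend on $m$, we conclude that
$$(e-1)\gamma\le2e^2\varepsilon+o(1).$$

On the other hand, $\xi_m$ is independent of $\Pi_{m-1}\mathbf 1_U$. Hence
$$\gamma\ge\mathbb E[g\operatorname{sgn}(\xi_m)\,\Pi_{m-1}\mathbf 1_U]-G\|\mathbf 1_U-\Pi_{m-1}\mathbf 1_U\|_1\ge\sqrt{2/\pi}\,\mu(U)-\varepsilon-o(1).$$
Letting $m\to\infty$ and then $\varepsilon\to0$ gives $\mu(U)=0$.

### 4.3. Part 3

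By Part 1, there are $t\le T$ and a test function $\psi$ with $|\psi|\le\frac14$ such that
$$Y=\psi(\theta(t))-\mathbf E^*[\psi(\theta(t))\mid\theta(0)]$$
is nonzero. The marginal densities $\rho_s$ of $(1+Y)\mathbf P^*$ solve the continuity equation and lie in $[\frac12,\frac32]$. They satisfy $\rho_0=1$ and $\int(\rho_t-1)\psi\,d\mu=\mathbf E^*Y^2>0$.

### 4.4. Part 2

We first show that every bounded interval carries two distinct laws of white noise solutions. The symmetry $\theta(t)\mapsto-\theta(-t)$ turns $\mathbf P^*$ into a solution that branches backward in time. Glue its past to the future of $\mathbf P^*$, conditionally independently given $\theta(0)$. This gives a solution $\mathbf P$ on $[-T/2,T/2]$.

Both halves branch from almost every datum. We can therefore choose a function $Y_-$ of the past and a function $Y_+$ of the future with
$$|Y_\pm|\le1,\qquad\mathbf E[Y_\pm\mid\theta(0)]=0,\qquad Y_-Y_+\not\equiv0.$$
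The law $(1+Y_-Y_+)\mathbf P$ agrees with $\mathbf P$ on each half interval. It is thus a second white noise solution.

Now suppose that $\mathbf P^*$ were the only stationary law. The shift group on $L^2(\mathbf P^*)$ has countably many eigenfrequencies. So we can choose $T$ such that every function invariant under the shift by $T$ is invariant under all shifts.

Let $\mathbf P'$ be any $T$-periodic white noise solution, and let $\mathbf P'_a$ be its average over shifts in $[0,a]$, for $0<a\le T$. Then $\mathbf P'_T=\mathbf P^*$, so $\mathbf P'_a\le(T/a)\mathbf P^*$. The density of $\mathbf P'_a$ is invariant under the shift by $T$, hence under all shifts. Thus $\mathbf P'_a$ is stationary and equals $\mathbf P^*$. Letting $a\to0$ gives $\mathbf P'=\mathbf P^*$.

This contradicts the existence of two laws on $[0,T]$. So there are two stationary laws, and their convex combinations give infinitely many. ∎

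## 5. Proof of Theorem A

From now on $\delta=0$. This section does not use §§3–4.

### 5.1. Viscous approximations

A *viscosity* is a symmetric operator $\Gamma\ge0$ on real mean-zero $L^2(\mathbb T^2)$ whose Fourier matrix differs from that of $\Lambda^8$ in finitely many entries. Put
$$\mathcal S_\Gamma\psi=\langle\Gamma\theta,\nabla\psi\rangle-\operatorname{tr}(\Gamma\nabla^2\psi),\qquad\|F\|_\pm=\|(1+\mathcal S_\Gamma)^{\pm1/2}F\|_2.$$
On the kernel of an element of a Wiener chaos, $\mathcal S_\Gamma$ acts as the sum of $\Gamma$ over the slots. Also $\|\psi\|_+^2=\|\psi\|_2^2+\|\Gamma^{1/2}\nabla\psi\|_2^2$.

For polynomials of degree at most $d$, Leibniz's rule and (5) give $\|FF'\|_+\le C_d\|F\|_+\|F'\|_+$. By duality,
$$\|FF'\|_-\le C_d\|F\|_+\|F'\|_-,\tag{15}$$
with $C_d$ independent of $\Gamma$.

For a bounded multiplier $\mathsf m$ put
$$B_k[\mathsf m]=\sum_p\mathsf m(p)\,c(p,k-p)\theta_p\theta_{k-p}.$$
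Since $1+\Gamma\ge c_\Gamma\Lambda^8$, (3) shows that this series converges in $\|\cdot\|_-$, uniformly over $|\mathsf m|\le1$. By (15), for every polynomial $\psi$ the expression $L^N\psi:=\sum_kB_k^N\partial_k\psi$ converges in this norm as $N\to\infty$. We call the limit $L\psi$.

We consider stationary laws $\mathbf P$ with marginal $\mu$ on paths whose Fourier coordinates are continuous. The path space carries the topology of locally uniform convergence of each coordinate. For a polynomial $F$ put
$$I_t(F)=\int_0^tF(\theta(s))\,ds,\qquad|F|_{\mathbf P}=\sup_{0<t\le1}t^{-1/2}\|I_t(F)\|_{L^4(\mathbf P)}.$$
The quantity $|F|_{\mathbf P}$ is continuous under weak convergence of such laws. Indeed, $\|I_t(F)-I_s(F)\|_r\le|t-s|\,\|F\|_r$ for every $r$, which gives both uniform integrability and equicontinuity in $t$.

Let $\mathcal K(\Gamma)$ be the set of such laws that satisfy
$$\limsup_{N\to\infty}\big\|\psi(\theta(t))-\psi(\theta(0))-I_t(L^N\psi\mp\mathcal S_\Gamma\psi)\big\|_4\le C_0t^{1/2}\|\Gamma^{1/2}\nabla\psi\|_4\tag{16}$$
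for both signs, all real polynomials $\psi$, and $0<t\le1$. Here $C_0$ is $\sqrt2$ times the Burkholder–Davis–Gundy constant in $L^4$.

Subtracting the two versions of (16) bounds $I_t(\mathcal S_\Gamma\psi)$. Writing $F=(1+\mathcal S_\Gamma)\psi$ and using (5), we get
$$|F|_{\mathbf P}\le C_d\|F\|_-\qquad(\deg F\le d,\ \mathbf P\in\mathcal K(\Gamma)),\tag{17}$$
with $C_d$ independent of $\Gamma$. So $I_t$ extends to $\|\cdot\|_-$-limits of polynomials of bounded degree, and (16) holds with $L$ in place of $L^N$.

Adding the two versions for linear $\psi$ gives
$$\|\theta_k(t)-\theta_k(0)-I_t(B_k)\|_4\le Ct^{1/2}\Gamma_{kk}^{1/2}.\tag{18}$$

**Lemma 5.** *$\mathcal K(\Gamma)$ is nonempty.*

*Proof.* For large $N$, consider on the modes $|k|\le N$ the equation
$$d\theta=(B^N(\theta)-\Gamma\theta)\,dt+\sqrt{2\Gamma}\,dW,$$
with the other modes frozen. Solutions are global because $\langle\theta,B^N(\theta)\rangle=0$.

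The Galerkin flow preserves $\mu$, and the Ornstein–Uhlenbeck part is reversible. So $\mu$ is invariant, and the time reversal of the stationary process solves the same equation with $-B^N$ in place of $B^N$. Itô's formula, applied forward and backward, gives the inequality in (16) at this value of $N$, for polynomials in these modes.

The analogues of (17) and (18) follow, uniformly in $N$. They give tightness by Kolmogorov's criterion. Since $L^N\psi$ is Cauchy in $\|\cdot\|_-$, every limit point satisfies (16). ∎

### 5.2. Replacing one viscous direction by the nonlinearity

**Proposition 6.** *Let $\Gamma$ be a viscosity, and let $\phi\ne0$ be a real mean-zero trigonometric polynomial with $\Gamma^\circ:=\Gamma-\phi\otimes\phi\ge0$. For all large integers $M$ there are viscosities $\Gamma^M$ with the following properties. Norms refer to $\Gamma^M$, and constants depend only on $\Gamma$ and $\phi$.*

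(a) *$\Gamma^M=\Gamma^\circ$ on the modes $|k|\le M$, and $\Gamma^M_{kk}\le\max(\Gamma_{kk},2^8|k|^8)$ for all $k$.*

(b) *If $|\mathsf m|\le1$, then $\|B_k[\mathsf m]\|_-\le C|k|^3$. If in addition $|k|\le M$ and $\mathsf m$ vanishes on $|p|\le R$, where $R\ge1$, then*
$$\|B_k[\mathsf m]\|_-\le|\phi_k|+C|k|^2/R+C/M.$$

(c) *Every sequence $\mathbf P^M\in\mathcal K(\Gamma^M)$ is tight, and its limit points lie in $\mathcal K(\Gamma)$.*

*Proof.* **Step 1: construction.** Let $S$ be the Fourier support of $\phi$, and let $\varrho=\max_{s\in S}|s|$. Take $M>10\varrho$ so large that $\Gamma^\circ=\Lambda^8$ on the modes $|k|>M$.

Choose a narrow closed cone with nonempty interior in which $(p^\perp\cdot s)(p\cdot s)\ne0$ for all $s\in S$ and $p\neq0$. By (4), $|c(p+s,-p)|\asymp|p|^{-1}$ for large $p$ in this cone.

Fix a nonzero smooth function $h_0$ on the unit circle, supported in the cone, with $0\le h_0\le1$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(0,1]$ and $\chi=1$ on $[2,\infty)$. Put
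$$h(p)=h_0\Big(\frac p{|p|}\Big)\chi\Big(\frac{|p|}M\Big)\chi\Big(\frac{R_M}{|p|}\Big),\qquad\kappa_p=\frac{h(p)}{M|p|},\qquad\mathcal A=\{p\in M(2\mathbb Z+1)^2:h(p)>0\}.$$
The sum $V=\sum_{p\in\mathcal A}\kappa_p^2$ is continuous in $R_M$, and is comparable to $M^{-4}\log(R_M/M)$ when $R_M/M$ is large. Choose $R_M$ so that $V=M$. This is where the logarithmic divergence is used. We then have
$$\sum_{p\in\mathcal A}|p|^{-2}\lesssim M^2V.\tag{19}$$

For $p\in\mathcal A$, let $f_p$ be the $L^2$-normalization of
$$e_p+\sum_{s\in S}a_{p,s}e_{p+s},\qquad a_{p,s}=\frac{\kappa_p\phi_s}{4c(p+s,-p)}=O(M^{-1}).$$
Put $f_{-p}=\bar f_p$ and $\kappa_{-p}=\kappa_p$. The *clusters* $\pm(p+(S\cup\{0\}))$ are pairwise disjoint and lie in $\{|k|>M\}$. Let $P_p$ be the orthogonal projection onto the span of $f_p$ and $\bar f_p$. Put $P=\sum_{\mathcal A}P_p$ and $P^\perp=1-P$.

Define $\Gamma^M=\Gamma^\circ$ off the clusters, and
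$$\Gamma^M=\tfrac V2P_p+|p|^8(1-P_p)\quad\text{on the cluster of }p.$$
This gives (a).

The variables $y_p=\int\theta\bar f_p$, for $p\in\mathcal A$, are independent standard complex Gaussians. Write $\mathcal S=\mathcal S_{\Gamma^M}$ and put
$$Z=\sum_{p\in\mathcal A}\kappa_p(|y_p|^2-1).$$
Then $\mathbb EZ^2=V$ and $\mathcal SZ=VZ$.

We need one general estimate. For a tensor $\mathcal T$ of order at most three, not necessarily symmetric, let $\mathcal W(\mathcal T)$ be the corresponding Wick polynomial. Then
$$\|\mathcal W((P^\perp\otimes1)\mathcal T)\|_-\lesssim\|(\Lambda^{-4}\otimes1)\mathcal T\|_{\ell^2}.\tag{20}$$
To prove it, let $\tilde\Lambda$ equal $|p|$ on the cluster of $p$ and $\Lambda$ elsewhere. This operator is comparable to $\Lambda$, commutes with $P$, and satisfies $1+\Gamma^M\gtrsim\tilde\Lambda^8P^\perp$. So on tensors, $1+\mathcal S\gtrsim1+\tilde\Lambda^8P^\perp\otimes1$. Invert this inequality, and use that symmetrization is an orthogonal projection commuting with $\mathcal S$. This gives (20).

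**Step 2: the nonlinearity.** Split the kernel of $B_k[\mathsf m]$ according to
$$1=P\otimes P+P^\perp\otimes1+P\otimes P^\perp .$$
By (3) and (20), the last two parts have $\|\cdot\|_-$-norm $O(|k|^2)$. This improves to $O(|k|^2/R)$ if only pairs with $\max(|p|,|q|)>R$ occur.

On the $P\otimes P$ part, $\mathcal S$ acts as multiplication by $V$. If $|k|>M$, then (3) and (19) bound its $\|\cdot\|_-$-norm by $C|k|^2M\le C|k|^3$.

If $|k|\le M$, only $f_p$ paired with $f_{-p}$ can produce frequency $k$. The $P\otimes P$ part is then $\sum_{\mathcal A}\beta_p(|y_p|^2-1)$ for some coefficients $\beta_p$. For $\mathsf m=1$, the terms of $\beta_p$ that are linear in $a$ are, before normalization of $f_p$,
$$2c(p+k,-p)a_{p,k}+2c(p,k-p)\bar a_{p,-k}=\tfrac12\kappa_p\phi_k+\tfrac12\kappa_p\phi_k.$$
Here $a_{p,k}=0$ for $k\notin S$. All other contributions are $O(M^{-2}|p|^{-1})$, and by (19) their $\ell^2$ norm is $O(V^{1/2}/M)$. For general $|\mathsf m|\le1$, the same computation gives $|\beta_p|\le\kappa_p|\phi_k|+O(M^{-2}|p|^{-1})$.

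This proves (b). It also shows that, for $N\le M$ and $|k|\le M$,
$$\|B_k-B_k^N-\phi_kZ\|_-\lesssim|k|^2/N+1/M.\tag{21}$$

**Step 3: the evolution of $Z$.** We claim that
$$\|V^{-1}LZ+\langle\theta,\phi\rangle\|_-\to0\qquad(M\to\infty).\tag{22}$$
By (6), $LZ$ has components only in the first and third chaoses.

For the first chaos, use $\langle LZ,\theta_k\rangle=-\langle Z,B_k\rangle$. This vanishes for $|k|>2\varrho$. For the other $k$ it equals $-V(\bar\phi_k+O(1/M))$, by Step 2. It remains to show that the third-chaos component has $\|\cdot\|_-$-norm $O(V^{1/2})$.

We have $\nabla Z=K\theta$, where $K=\sum_{\mathcal A}\kappa_pP_p$ and $\|K\|_{\rm HS}^2=2V$. The third-chaos component is the Wick ordering of $-\langle K\theta,u(\theta)\cdot\nabla\theta\rangle$.

Write $\theta=y+v$ with $y=P\theta$ and $v=P^\perp\theta$. No three cluster frequencies sum to zero, because a sum of three odd multiples of $M$ has modulus at least $M$. Using also that $u(v)\cdot\nabla$ is antisymmetric, we get
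$$\langle K\theta,u(\theta)\cdot\nabla\theta\rangle=\langle K\theta,u(\theta)\cdot\nabla v\rangle+\tfrac12\langle y,[K,u(v)\cdot\nabla]y\rangle.$$
In each term, replace the displayed $v$ by $e_s$ and consider the remaining bilinear form.

The first form has Hilbert–Schmidt norm at most $|s|\,\|K\|_{\rm HS}$, since $u$ is an isometry on $L^2$.

The second form has entries $\frac12(\kappa_p-\kappa_{p'})\int\bar f_p\,u(e_s)\cdot\nabla f_{p'}$, for $p,p'\in\pm\mathcal A$. These vanish unless $|p-p'-s|\le2\varrho$, which leaves at most one $p'$ for each $p$. Put $n=\min(|p|,|p'|)$. Since $u(e_s)$ is divergence free, the integral is $O(n)$. Since $|\nabla h(p)|\lesssim1/|p|$, we have $|\kappa_p-\kappa_{p'}|\lesssim|s|/(Mn^2)$. Finally, $|p|\lesssim n|s|$. Each entry is therefore $O(|s|^2/(M|p|))$. By (19), the Hilbert–Schmidt norm is $O(|s|^2V^{1/2})$.

By (20), the squared norm of the third-chaos component is $\lesssim V\sum_s|s|^{4-8}\lesssim V$. This proves (22).

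We record some further properties of $Z$. The function $V^{-1}Z^2-1$ has mean zero, is bounded in $L^2$, and depends only on $P\theta$. On such functions $\mathcal S\ge V/2$. Hence
$$\|V^{-1}Z^2-1\|_-\to0,\qquad\|Z/V\|_2\to0,\qquad\|Z/V\|_+\le\sqrt2.\tag{23}$$
Moreover, since $\sum\kappa_p^4\le V$,
$$|(\Gamma^M)^{1/2}\nabla(Z/V)|^2=V^{-1}\sum_{\mathcal A}\kappa_p^2|y_p|^2\to1\quad\text{in }L^2.\tag{24}$$

**Step 4: proof of (c).** Tightness follows from (a), (b), (17) and (18).

Fix a real polynomial $\psi$, and let a prime denote differentiation in the direction $\phi$. Put $\psi^M=\psi\pm(Z/V)\psi'$. For large $M$,
$$(L\mp\mathcal S)\psi^M=(L\psi-Z\psi')\pm\frac{LZ}V\psi'\pm\frac ZVL\psi'\mp\mathcal S_{\Gamma^\circ}\psi-\frac ZV\mathcal S_{\Gamma^\circ}\psi'.$$
Apply (21) to $L\psi$ and $L\psi'$, and use (15), (22) and (23). For each fixed $N$, the right side equals
$$L^N\psi\pm\big(\psi''-\langle\theta,\phi\rangle\psi'\big)\mp\mathcal S_{\Gamma^\circ}\psi=L^N\psi\mp\mathcal S_\Gamma\psi,$$
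up to an error of bounded degree whose $\|\cdot\|_-$-norm is at most $C_\psi/N+o(1)$ as $M\to\infty$.

Furthermore, $\psi^M\to\psi$ in $L^4$. By (23) and (24),
$$|(\Gamma^M)^{1/2}\nabla\psi^M|^2\to|(\Gamma^\circ)^{1/2}\nabla\psi|^2+(\psi')^2=|\Gamma^{1/2}\nabla\psi|^2\quad\text{in }L^2.$$

Apply (16) under $\mathbf P^M$ to $\psi^M$, and bound the error by (17). Let $M\to\infty$ along a convergent subsequence, and then let $N\to\infty$. The limit law satisfies (16) for $\Gamma$, with the same constant $C_0$. ∎

### 5.3. Removing the viscosity

Fix $\nu\ge1$ and $k_0=(1,0)$. Let $\Gamma_0$ be $\Lambda^8$ plus $\nu$ times the projection onto the modes $|k|=1$. By (17), $|\theta_{k_0}|_{\mathbf P}\le C\nu^{-1/2}$ for all $\mathbf P\in\mathcal K(\Gamma_0)$.

List the real Fourier basis $b_1,b_2,\dots$ in order of nondecreasing frequency. We construct viscosities $\Gamma_n$ that vanish on $b_1,\dots,b_n$. For integers $R\ge0$ define
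$$\Theta_n(k,R)=\sup\big\{|B_k[\mathsf m]|_{\mathbf P}:\ \mathbf P\in\mathcal K(\Gamma_n),\ |\mathsf m|\le1,\ \mathsf m=0\text{ on }|p|\le R\big\}.$$
By (17), $\Theta_0(k,0)\le C|k|^2$, and $\Theta_n(k,R)\to0$ as $R\to\infty$ for each fixed $n$ and $k$.

If $\Gamma_{n-1}b_n=0$, put $\phi^{(n)}=0$ and $\Gamma_n=\Gamma_{n-1}$. Otherwise put
$$\phi^{(n)}=\Gamma_{n-1}b_n\big/\langle b_n,\Gamma_{n-1}b_n\rangle^{1/2}.$$
The operator $\Gamma_{n-1}-\phi^{(n)}\otimes\phi^{(n)}$ is nonnegative by Cauchy–Schwarz, and it vanishes on $b_1,\dots,b_n$. Let $\Gamma_n$ be the viscosity $\Gamma^M$ given by Proposition 6 for $\Gamma_{n-1}$ and $\phi^{(n)}$. We claim that for $M$ large enough,
$$\Theta_n(k,R)\le\Theta_{n-1}(k,R)+C|\phi^{(n)}_k|+2^{-n}|k|^4\qquad\text{for all }k,R,\tag{25}$$
where $C$ is the absolute constant in (17) for degree two.

For $|k|$ above a threshold independent of $M$, (25) follows from the first bound in Proposition 6(b). For each of the finitely many other $k$, split $\mathsf m$ at a large radius $R'$. By the second bound in (b), the outer part contributes at most $C|\phi^{(n)}_k|+2^{-n-1}$ once $R'$ and $M$ are large.

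The inner parts range over a compact set of polynomials, and they are nonzero only for the finitely many values $R<R'$. By Proposition 6(c) and the continuity of $|\cdot|_{\mathbf P}$, they contribute at most $\Theta_{n-1}(k,R)+2^{-n-1}$ for large $M$. This proves (25).

By (c) again, we may also require that $\sup_{\mathbf P\in\mathcal K(\Gamma_n)}|\theta_{k_0}|_{\mathbf P}$ increases by at most $2^{-n}\nu^{-1/2}$ at step $n$.

For $n>C|k|^2$ we have $\Gamma_ne_k=0$ and $\phi_k^{(n)}=0$. For every $n$, Proposition 6(a) gives $|\phi_k^{(n)}|^2\le(\Gamma_{n-1})_{kk}\le C_\nu|k|^8$. Summing (25), we find that $\Theta=\sup_n\Theta_n$ satisfies
$$\Theta(k,0)\le C_\nu|k|^6,\qquad\lim_{R\to\infty}\Theta(k,R)=0.\tag{26}$$
For the second assertion, sum (25) from a large index $n_0$ onward, and use that $\Theta_n(k,R)\to0$ for each $n\le n_0$.

Choose $\mathbf P_n\in\mathcal K(\Gamma_n)$ as in Lemma 5. For $n>C|k|^2$, (18) gives
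$$\theta_k(t)-\theta_k(0)=I_t(B_k)\quad\text{under }\mathbf P_n.$$
By (26) the sequence $\mathbf P_n$ is tight. Let $\mathbf P^\nu$ be a limit point. It is stationary and has marginal $\mu$.

For finitely supported $\mathsf m$, every $R$, and $t\le1$, passing to the limit gives
$$\|\theta_k(t)-\theta_k(0)-I_t(B_k[\mathsf m])\|_{L^4(\mathbf P^\nu)}\le t^{1/2}\Big(C_\nu|k|^6\sup_{|p|\le R}|1-\mathsf m(p)|+(1+\|\mathsf m\|_\infty)\,\Theta(k,R)\Big).\tag{27}$$
By approximation, (27) also holds for summable $\mathsf m$.

Taking $\mathsf m=0$ and applying Lemma 1 shows that the paths are continuous in $H^{-1-}$. Next take $\mathsf m(p)=\zeta(p/N)\zeta((k-p)/N)$. By (26), the left side of (27) tends to zero as $N\to\infty$, and it is $O(|k|^6)$ uniformly in $N$. Summing against the Fourier coefficients of $\varphi$ and using stationarity gives (2).

Thus **$\mathbf P^\nu$ is a stationary white noise solution of SQG.** By construction,
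$$|\theta_{k_0}|_{\mathbf P^\nu}\le C\nu^{-1/2}.\tag{28}$$

### 5.4. Non-uniqueness

No white noise solution has $|\theta_{k_0}|_{\mathbf P}=0$, since $\theta_{k_0}$ is continuous and $\theta_{k_0}(0)\ne0$ almost surely. By (28), the laws $\mathbf P^\nu$ with $\nu\in\mathbb N$ therefore include infinitely many distinct ones.

Let $\mathbf P^*=\sum_\nu\alpha_\nu\mathbf P^\nu$ be a mixture with positive weights satisfying $\sum\alpha_\nu C_\nu^4<\infty$. By (27) and dominated convergence, it is a stationary white noise solution.

Suppose that under $\mathbf P^*$, for some $T\in(0,1]$, the path on $[0,T]$ is a function $\Phi(x)$ of the initial datum for all $x$ in a set $U$. Then the same $\Phi$ describes every $\mathbf P^\nu$. By (28), for $t\le T$ and every $\nu$,
$$\int_U\Big|\int_0^t\Phi(x)_{k_0}(s)\,ds\Big|^4\mu(dx)\le C\nu^{-2}.$$
So the left side vanishes. By continuity of the paths, $x_{k_0}=0$ for almost every $x\in U$, and hence $\mu(U)=0$. Thus $\mathbf P^*$ is branching. ∎
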